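\documentclass[12pt]{article}
\title{On flat deformations of symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb}
\def\O{{\mathcal O}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\C{{\mathbf C}}
\def\A{{\mathbf A}}
\def\IO{I\Omega}

\begin{document}
\maketitle

\section{Introduction}

This paper concerns the local deformation theory of complex symplectic varieties. Following Beauville [Be], we call a normal variety $X$ {\em symplectic} if $X_{reg}$ carries a closed non-degenerate algebraic 2-form $\omega$ whose pull-back to a resolution has no poles. A variety covered by such open sets is said to have {\em symplectic singularities}. An affine variety $X$ is {\em unobstructed} if, for every surjection $A' \to A$ of Artinian local $\C$-algebras, every flat deformation of $X$ over $A$ lifts to $A'$. The form $\omega$ is not required to deform.

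Namikawa showed that a projective symplectic variety has a smooth Kuranishi space if it has terminal singularities or a symplectic resolution [Na 1]. He extended this to varieties with a {\bf Q}-factorial terminalization [Na 2], which always exists by [BCHM]. These proofs rest on the Hodge theory of a compact variety. For affine symplectic varieties he showed that {\em Poisson} deformations are unobstructed ([Na 4], cf.\ also [G-K]). Poisson deformations depend on finitely many parameters, whereas the space of first order flat deformations often has infinite dimension. So these results leave the following question open.
\vspace{0.2cm}

{\bf Problem}. {\em Can a flat deformation of a symplectic singularity be obstructed?}
\vspace{0.2cm}

We show that it cannot, with no assumption on the dimension or the singular locus.
\vspace{0.2cm}

{\bf Main Theorem}. {\em Every affine variety with symplectic singularities is unobstructed.}
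\vspace{0.2cm}

{\bf Example}: The theorem applies to normalizations of nilpotent orbit closures and to all quotients $\C^{2n}/G$ by finite subgroups $G \subset Sp(2n)$. The obstruction space $T^2$ need not vanish. For the closure of the minimal nilpotent orbit $U$ of $\mathfrak{sl}_3$ it is dual to $H^1(U,\Omega^1_U)$, which contains the non-zero Chern class of a line bundle coming from $\mathbf{P}^2$. Nor is it enough that the singularities are rational and Gorenstein: the cone over a del Pezzo surface of degree 6 has a reducible Kuranishi space [Al].
\vspace{0.2cm}

The last section contains two consequences.
\vspace{0.2cm}

{\bf Corollary 1}. {\em The Kuranishi space of an isolated symplectic singularity is smooth. In particular, any two smoothings of it have diffeomorphic Milnor fibers.}
\vspace{0.2cm}

{\bf Corollary 2}. {\em Let $L$ be an ample line bundle on a normal projective variety $Z$. If $\mathrm{Spec}\bigoplus_{j\ge 0} H^0(Z,L^j)$ has symplectic singularities, then the Kuranishi space of $Z$ is smooth.}
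\vspace{0.2cm}

Corollary 2 applies, for instance, to the projectivization of any normal nilpotent orbit closure.
\vspace{0.2cm}

{\bf Remark 1}. The proof has three parts.

(1) For an isolated singularity of dimension 4 we pass to characteristic $p$. There the derivations of a quantization give an unobstructed deformation problem which maps onto ours. The quantization is that of Bezrukavnikov and Kaledin [B-K], which Kaledin [Ka 2] used to produce rigid bundles on symplectic resolutions. Our use of weights and the Cartier operator follows the pattern of [D-I] and [Ha].

(2) For terminal singularities we show that an obstruction is visible in codimension 4. This uses duality for Hodge modules, in the manner of [K-S]. The action of $\omega$ on intersection cohomology was studied earlier by Tighe [Ti].

(3) The general case is reduced to the terminal one by two results of Namikawa: a {\bf Q}-factorial terminalization deforms in a locally trivial way, and a general deformation turns its contraction map into an isomorphism. He proved them for projective varieties in [Na 2]; we use his versions for cones.
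\vspace{0.2cm}

{\bf Remark 2}. We rely on the recent proof by Xu and Zhuang [X-Z] of Kaledin's conjecture that symplectic singularities are conical. Main Theorem is a statement about infinitesimal deformations, and it does not decide which symplectic singularities are smoothable.

\section{Proof of Main Theorem}

(i) {\bf Obstructions}: For a flat map $X \to S$ of affine $\C$-schemes of finite type, put $T^i_{X/S} := \mathrm{Ext}^i(L_{X/S},\O_X)$, where $L_{X/S}$ is the cotangent complex. We omit $S$ when it is a point. It is enough to lift deformations along small extensions $A' \to A$, that is, those with one-dimensional kernel. We use the following standard facts [Il].
\vspace{0.12cm}

(i-a): A deformation $X_A$ has an obstruction $o(X_A) \in T^2_X$, which is zero if and only if $X_A$ lifts to $A'$. In that case $T^1_X$ acts transitively on the isomorphism classes of liftings. The same holds for deformations relative to $S$.

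The obstruction is functorial. Thus it vanishes near a closed point $x$ if the completed local ring of $X_A$ at $x$ lifts to a flat $A'$-algebra. If $g: X' \to X$ is a smooth map of affine schemes, then $T^2_{X'} = g^*T^2_X$, and $X_A$ induces a deformation of $X'$ with obstruction $g^*o(X_A)$. Hence {\em $X$ is unobstructed if it is covered by the images of smooth maps from unobstructed affine schemes}.
\vspace{0.12cm}

(i-b): Suppose that $X$ is Cohen-Macaulay and that $X\to S$ is smooth on an open set $V$ whose complement has codimension $\geq 3$. Then $T^2_{X/S} \to H^2(V,\Theta_{V/S})$ is injective, because the Ext groups with support in $X\setminus V$ vanish in degrees $\le 2$.
\vspace{0.2cm}

{\bf Lemma 1}. {\em Let $t: \X \to \A^1$ be a flat map with $\X$ affine, and put $X := t^{-1}(0)$. Assume that $\X \setminus X$ is unobstructed and that $T^2_{\X/\A^1}$ has no $t$-torsion. Then $X$ is unobstructed.}
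\vspace{0.12cm}

{\em Proof}. We have $T^2_{\X} = T^2_{\X/\A^1}$ since $\A^1$ is smooth and $\X$ is affine. Any obstruction for $\X$ vanishes on $\X\setminus X$, so it is $t$-torsion and hence zero. Therefore a pair $(\X_A,t_A)$, consisting of a deformation of $\X$ and a lift of the function $t$, always lifts to $A'$.

It remains to see that every deformation of $X$ is the zero scheme of $t_A$ for such a pair. We use induction on the length of the base. Let $X_{A'}$ be given, with $X_A = \{t_A = 0\}\subset \X_A$. Choose a lifting $(\X_{A'},t_{A'})$. Then $\{t_{A'}=0\}$ and $X_{A'}$ differ by an element of $T^1_X$. In the exact sequence
$$T^1_{\X/\A^1} \to T^1_X \to T^2_{\X/\A^1} \stackrel{t}\to T^2_{\X/\A^1}$$
the last map is injective. So this element comes from $T^1_{\X/\A^1}$, and we remove it by changing the lifting of the pair. Q.E.D.
\vspace{0.2cm}

(ii) {\bf Symplectic singularities}: They are rational and Gorenstein [Be]. They are terminal if and only if the singular locus has codimension $\ge 4$ [Na 6]. An affine symplectic variety is {\em conical} if its ring is non-negatively graded, with degree zero part $\C$, and $\omega$ is homogeneous of some weight $l>0$. We need three results.
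\vspace{0.12cm}

(ii-a) ([Ka 1, Theorems 2.3, 2.5]): {\em Stratify a symplectic variety $X$ by taking singular loci repeatedly. The connected components of the strata are the symplectic leaves, and the normalization of the closure of a leaf is a symplectic variety.}

Let $\Sigma^0$ be the union of the leaves of codimension 2. Along $\Sigma^0$, the variety $X$ is locally a product of $\Sigma^0$ and a rational double point. The complement of $X_{reg}\cup\Sigma^0$ has codimension $\geq 4$.
\vspace{0.12cm}

(ii-b) ([X-Z, Theorem 6.2 and its corollary], cf.\ also [N-O], [Od]): {\em The completion of a symplectic variety at a closed point is isomorphic to the completion of a conical symplectic variety at its vertex.} By [Ar], the two points then have a common \'etale neighborhood.
\vspace{0.12cm}

(ii-c) ([Na 3], [Na 4, Section 5], [Na 5]): {\em Let $X$ be conical and let $\pi: Y \to X$ be a {\bf Q}-factorial terminalization. There are $\C^*$-equivariant maps
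$$\Y \stackrel{\Pi}\longrightarrow \X \stackrel{t}\longrightarrow \A^1,$$
with $t$ of positive weight, such that $\Y$ and $\X$ are Poisson deformations of $Y$ and $X$, the variety $\X$ is affine, and $\Pi$ is a projective birational map extending $\pi$. Over $t \neq 0$, the map $\Pi$ is an isomorphism and the fibers are symplectic varieties with terminal singularities. As a flat deformation of $Y$, the family $\Y$ is locally trivial.}

This family is the restriction of the universal Poisson deformation of $Y$ to a general line; if the base of the latter is a point, we take the trivial family. By Artin approximation, $\Y\to\A^1$ is analytically a product near each point of $Y$. Over $X_{reg}\cup\Sigma^0$, the map $\pi$ is the minimal resolution of the transversal rational double points.
\vspace{0.2cm}

(iii) {\bf The intersection complex}: Let $W \subset \A^e$ be an affine variety of dimension $d$ with rational Gorenstein singularities. Let $(\M,F)$ be the filtered right $D$-module underlying the Hodge module $IC_W$. We number the filtration so that $F_0\M$ is its first non-zero term. The graded pieces of the de Rham complex give, after a shift, complexes $\IO^q_W$ of coherent sheaves which restrict to $\Omega^q$ on $W_{reg}$. They have the following properties ([Sa], cf.\ [K-S, Sections 4, 8]).
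\vspace{0.12cm}

(iii-a): $\IO^d_W = F_0\M = \omega_W$, and $\IO^{d-1}_W$ is the complex
$$F_0\M \otimes \Theta_{\A^e} \longrightarrow Gr^F_1\M$$
placed in degrees 0 and 1.

(iii-b): Put $K^{\vee} := R\mathcal{H}om(K,\omega_W)$. Then $(\IO^q_W)^{\vee} \cong \IO_W^{d-q}$.

(iii-c): Let $\nu: \tilde W \to W$ be a projective resolution which is an isomorphism over $W_{reg}$. Then $R\nu_*\Omega^q_{\tilde W}$ is the direct sum of $\IO^q_W$ and a complex supported on $\mathrm{Sing}(W)$.
\vspace{0.2cm}

In the next two lemmas, $V \subset W_{reg}$ is an open set whose complement $Z := W\setminus V$ has codimension $\geq 3$.
\vspace{0.2cm}

{\bf Lemma 2}. {\em For any $\eta \in H^0(V,\Omega^{d-2}_V)$, the composite
$$H^2(W,\IO^1_W) \to H^2(V,\Omega^1_V) \stackrel{\eta\wedge}\longrightarrow H^2(V,\Omega^{d-1}_V)$$
is zero.}
\vspace{0.12cm}

{\em Proof}. Since $W$ has rational singularities, $\eta$ extends to $\tilde W$ [K-S]. By (iii-c) for $q=1$, the image of the composite comes from $H^2(\tilde W,\Omega^{d-1}_{\tilde W})$. By (iii-c) for $q = d-1$, it then comes from $H^2(W,\IO_W^{d-1})$. This group is zero by (iii-a), because $W$ is affine. Q.E.D.
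\vspace{0.2cm}

{\bf Lemma 3}. {\em Let $K$ be a complex of coherent sheaves on $W$ in degrees $0$ and $1$, with $H^1(K)$ supported on $Z$. Assume that there is a surjection $H^1(K) \to \bar M$ whose kernel is supported in codimension $\geq 4$, where $\bar M$ is zero or Cohen-Macaulay of codimension $3$. Then the cokernel of
$$H^2(W,K^{\vee}) \to H^2(V,K^{\vee})$$
has no associated prime of height $\geq 5$.}
\vspace{0.12cm}

{\em Proof}. Define $K_1$ by the triangle $K_1 \to K \to \bar M[-1]$. Its dual is
$$\mathcal{E}xt^3(\bar M,\omega_W)[-2] \to K^{\vee} \to K_1^{\vee}.$$
Thus $H^2(W,K^\vee) \to H^2(W,K_1^\vee)$ is surjective, and the two complexes agree on $V$. Replacing $K$ by $K_1$, we may assume that $H^1(K)$ is supported in codimension $\geq 4$.

Let $x\in Z$ be a scheme-theoretic point of codimension $c$ in $W$. By local duality, $H^i_x(K^\vee_x)$ is the Matlis dual of $H^{c-i}(K)_x$. Since $c\ge 3$, it vanishes for $i \le 2$. It also vanishes for $i=3$ if $c \geq 5$.

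The first vanishing gives $H^i_Z(K^\vee) = 0$ for $i \le 2$. Consequently
$$H^0_x(H^3_Z(K^\vee)_x) = H^3_x(K^\vee_x),$$
so $H^3_Z(K^\vee)$ has no associated prime of height $\geq 5$. The cokernel in question is a submodule of $H^3_Z(K^\vee)$. Q.E.D.
\vspace{0.2cm}

(iv) {\bf Four-dimensional cones}:
\vspace{0.2cm}

{\bf Proposition 1}. {\em Let $C$ be a conical symplectic variety of dimension $4$ such that $U := C\setminus\{0\}$ is smooth. Then $C$ is unobstructed.}
\vspace{0.2cm}

A subscript $w$ will denote the part of weight $w$. The quotient $Q = [U/\C^*]$ is a projective orbifold of dimension 3 on which $\O_Q(1)$ is positive. The weight $w$ part of $\Omega^q_U$ is an extension of $\Omega^{q-1}_Q(w)$ by $\Omega^q_Q(w)$. The Akizuki-Nakano vanishing theorem on $Q$ gives $H^0(U,\Omega^2)_w = 0$ for $w<0$, and $H^2(U,\Omega^3)_w = 0$ for $w>0$. The isomorphism $\omega\wedge: \Omega^1_U \to \Omega^3_U$ raises weights by $l>0$. Hence
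\begin{equation}
H^0(U,\Omega^2)_w = 0 \quad (w<0), \qquad H^2(U,\Omega^1)_w = 0 \quad (w \geq 0).
\end{equation}
By Serre duality and Serre vanishing on $Q$, there is a constant $b>0$ such that
\begin{equation}
H^i(U,\Omega^q)_w = 0 \quad (i \le 2,\ w < -b, \mbox{ all } q).
\end{equation}

Choose a model of $C$, of its grading and of $\omega$ over a finitely generated subring $S \subset \C$. After localizing $S$, the scheme $U_S$ is smooth and symplectic over $S$. We may also assume that all $H^i(U_S,\Omega^q_{U_S/S})$ are free over $S$ ([H-R, Theorem 3.4]), so that they commute with base change.

Let $k$ be an algebraic closure of the residue field at a closed point of $\mathrm{Spec}\,S$, and let $p$ be its characteristic. Then (1) and (2) hold for $U_k$, and $H^2(U_k,\O)=0$. Localizing $S$ further, we arrange that $p > \max(2,l,b)$ for every such $k$. We also arrange that Frobenius is injective on $H^3(U_k,\O) = H^4_{\{0\}}(\O_{C_k})$. This is possible because rational singularities are of $F$-rational type ([Ha], [M-S]).

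Write $B^q \subset Z^q \subset \Omega^q$ for the sheaves of locally exact and of closed forms on $U_k$.
\vspace{0.2cm}

{\bf Lemma 4}. $H^2(U_k,B^1) = H^2(U_k,Z^1) = 0$.
\vspace{0.12cm}

{\em Proof}. The sequence $0 \to \O^p \to \O \to B^1 \to 0$ identifies $H^2(B^1)$ with the kernel of Frobenius on $H^3(\O)$. This gives the first vanishing. For the second we use the sequences
$$0 \to Z^q \to \Omega^q \stackrel{d}\to B^{q+1} \to 0, \qquad 0 \to B^q \to Z^q \to \Omega^q \to 0.$$
The last map is the Cartier operator, which divides weights by $p$.

Suppose that $H^2(Z^1)_w \neq 0$. The Cartier operator embeds $H^2(Z^1)$ in $H^2(\Omega^1)$. By (1), $w/p$ is a negative integer, and so $w < -b$. Now consider the exact sequences
\begin{align*}
H^0(B^3)_w &\to H^1(Z^2)_w \to H^1(\Omega^2)_w,\\
H^0(\Omega^2)_{w/p} &\to H^1(B^2)_w \to H^1(Z^2)_w,\\
H^1(B^2)_w &\to H^2(Z^1)_w \to H^2(\Omega^1)_w.
\end{align*}
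By (1) and (2), the three middle terms vanish one after another. This is a contradiction. Q.E.D.
\vspace{0.2cm}

The form $\omega$ is exact on $U_k$, since $l\omega = d(i_E\omega)$ for the Euler field $E$. We apply the following existence theorem.
\vspace{0.12cm}

(iv-a) ([B-K, Theorem 1.23 and its proof]; for the hypothesis in this form see [B-V, Introduction]): {\em A smooth variety over $k$, $p>2$, with an exact symplectic form and with $H^2(\O/\O^p) = 0$ has a Frobenius-constant quantization.}
\vspace{0.12cm}

Thus $U_k$ has a sheaf $\O_h$ of $h$-adically complete flat $k[[h]]$-algebras with $\O_h/h = \O$, in which $h^{-1}[\:,\:]$ induces the Poisson bracket. Its center is identified with $\O^p[[h]]$, compatibly with $\O^p\subset\O$.

Let $\Theta'$ be the tangent sheaf of the $k$-variety $U' := (U_k,\O^p)$. For an affine open set $V\subset U_k$, let $\mathfrak{d}(V)$ be the Lie algebra of $k[[h]]$-linear derivations of $\O_h(V)$. Let $\mathfrak{a}(V)$ be the ideal formed by the derivations $h^{-1}\mathrm{ad}(f)$, $f\in \O_h(V)$.
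\vspace{0.2cm}

{\bf Lemma 5}. {\em Restriction to the center gives an exact sequence
$$0 \to \mathfrak{a}(V) \to \mathfrak{d}(V) \to h^{p-1}\Theta'(V)[[h]] \to 0.$$
Reduction modulo $h$, followed by contraction with $\omega$, gives isomorphisms $\mathfrak{a}(V)/h \cong B^1(V)$ and $\mathfrak{d}(V)/h \cong Z^1(V)$.}
\vspace{0.12cm}

{\em Proof}. A derivation preserves the center, so it is linear over $\O(V)^{p^2}[[h]]$. The algebra $\O_h(V)$ is finite over this ring. Hence derivations restrict to smaller affine open sets, all the modules in the statement are finitely generated, and we may check the assertions after completing at a closed point. Let $\Lambda$ be the completed algebra and $\Gamma$ its center.

An exact symplectic form has formal Darboux coordinates also in characteristic $p$. Indeed, its lowest non-constant homogeneous term is exact, so a coordinate change removes that term, and the new form is again exact. Thus $\Lambda/h = k[[z_1,\dots,z_4]]$ with $\{z_i,z_j\} = \epsilon_{ij}$ the standard symplectic matrix. Put $\partial_i := \{z_i,\cdot\}$. These operators are the partial derivatives for suitable linear coordinates $u_i$.

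We first show that the $z_i$ have lifts with $[\hat z_i,\hat z_j] = h\epsilon_{ij}$. Suppose that, for some $m \geq 1$ and $c_{ij}\in\Lambda/h$,
$$[\hat z_i,\hat z_j] \equiv h\epsilon_{ij} + h^{m+1}c_{ij} \pmod{h^{m+2}}.$$
By the Jacobi identity, $\gamma := \sum_{i<j} c_{ij}\,du_i\wedge du_j$ is closed. We have
$$[\hat z_i^p,\hat z_j] = \mathrm{ad}(\hat z_i)^p(\hat z_j) \equiv h^{m+p}\partial_i^{p-1}c_{ij} \pmod{h^{m+p+1}}.$$
So $\hat z_i^p$ is central modulo $h^{m+p}$. An element which is central modulo $h^r$ lies in $\Gamma + h^{r-1}\Lambda$; this follows by induction on $r$, as $\Gamma/h$ is the Poisson center of $\Lambda/h$. Write $\hat z_i^p \in \Gamma + h^{m+p-1}e_i$. Then $\partial_i^{p-1}c_{ij} = -\partial_j e_i$ in $\Lambda/h$, and therefore $\partial_i^{p-1}\partial_j^{p-1}c_{ij} = 0$. This says that the Cartier operator kills $\gamma$. Hence $c_{ij} = \partial_i a_j - \partial_j a_i$ for some $a_i$. Replacing $\hat z_i$ by $\hat z_i - h^m\hat a_i$ increases $m$ by one, and in the limit we obtain the required lifts.

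Rename them $x_1,x_2,y_1,y_2$, with $[x_i,y_j] = h\delta_{ij}$. Then $\Lambda$ is the completed Weyl algebra and $\Gamma = k[[x_i^p,y_i^p,h]]$. Let $D_i$ be the derivation which sends $y_i$ to $x_i^{p-1}$ and kills the other three generators. Let $D_i'$ send $x_i$ to $y_i^{p-1}$ and kill the others.

Modulo $h$, every derivation gives a closed 1-form, and the elements of $\mathfrak a$ give the exact forms. The four derivations $D_i$, $D_i'$ give $\pm x_i^{p-1}dx_i$ and $\pm y_i^{p-1}dy_i$, which form a basis of $Z^1/B^1$ over $\Gamma/h$. This proves the assertions modulo $h$, and also
$$\mathfrak{d} = \mathfrak{a} \oplus \bigoplus_i (\Gamma D_i \oplus \Gamma D_i').$$
Finally,
$$D_i(y_i^p) = \mathrm{ad}(y_i)^{p-1}(x_i^{p-1}) = -h^{p-1},$$
and $D_i$ kills the other generators of $\Gamma$. The same computation applies to $D_i'$. So these four derivations restrict to a basis of $h^{p-1}\mathrm{Der}_{k[[h]]}(\Gamma)$, which gives the exact sequence. Q.E.D.
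\vspace{0.2cm}

{\em Proof of Proposition 1}. Let $A' \to A$ be a small extension, with $\mathfrak{m}_{A'}^r = 0$, and let $C_A$ be a deformation. By (i-b) it suffices to show that the obstruction $o\in H^2(U,\Theta)$ of the induced deformation of $U$ is zero.

On a finite affine cover of $U$, this deformation is given by a \v{C}ech 1-cocycle with values in $\exp(\Theta\otimes\mathfrak{m}_A)$. Here $\exp$ means the nilpotent Lie algebra with the Campbell-Hausdorff product. The class $o$ is represented by the coboundary of a lift of the cocycle to $\exp(\Theta\otimes\mathfrak{m}_{A'})$.

Suppose that $o\ne 0$. We enlarge $S$ so that it contains $1/r!$ and all these data are defined over $S$. Since $H^2(U_S,\Theta)$ is free, $o$ remains non-zero over some $k$ as above. The map $f \mapsto f^p$ identifies $U_k$ with $U'$, up to the Frobenius automorphism of $k$. So we obtain a small extension of $k$-algebras, again written $A'\to A$, and a cocycle $g$ in $\exp(\Theta'\otimes\mathfrak{m}_A)$ whose obstruction in $H^2(U',\Theta')$ is non-zero. All Campbell-Hausdorff products below make sense because $p>r$.

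The \v{C}ech complexes of $\mathfrak a$ and $\mathfrak d$ on our cover are $h$-adically complete and have no $h$-torsion. By Lemmas 4 and 5, their reductions modulo $h$ have no $H^2$. By successive approximation, neither have the complexes themselves. Inverting $h$, we get an exact sequence of Lie algebras
$$0 \to \mathfrak{A} \to \mathfrak{D} \to \Theta'((h)) \to 0$$
on every intersection of members of the cover, with $\check H^2(\mathfrak{A}) = \check H^2(\mathfrak{D}) = 0$.

We claim that $g$ is the image of a cocycle in $\exp(\mathfrak{D}\otimes\mathfrak{m}_A)$. Take a small extension $A \to A/J$ and assume by induction that such a cocycle has been found over $A/J$. Lift it to a cochain over $A$ which maps to $g$. The coboundary of this cochain is a 2-cocycle with values in the central subgroup $\mathfrak{A}\otimes J$. As $\check H^2(\mathfrak{A}) = 0$, we can correct the cochain to a cocycle without changing its image. This proves the claim.

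Since $\check H^2(\mathfrak{D})=0$, this cocycle lifts to $A'$. Hence the obstruction of $g$ is zero in $\check H^2(\Theta'((h)))$. But the \v{C}ech complex of $\Theta'$ is a direct summand of that of $\Theta'((h))$, so the obstruction is zero in $H^2(U',\Theta')$. This is a contradiction. Q.E.D.
\vspace{0.2cm}

(v) {\bf Terminal singularities}:
\vspace{0.2cm}

{\bf Proposition 2}. {\em An affine symplectic variety $X$ with terminal singularities is unobstructed.}
\vspace{0.12cm}

{\em Proof}. Put $2n := \dim X$ and $V := X_{reg}$. The map $\omega^{n-1}\wedge:\Omega^1_V\to\Omega^{2n-1}_V$ is an isomorphism. So Lemma 2 shows that $H^2(X,\IO^1_X) \to H^2(V,\Omega^1_V)$ is zero. Apply Lemma 3 with $K = \IO^{2n-1}_X$ and $\bar M = 0$. It follows that $H^2(V,\Omega^1_V) \cong H^2(V,\Theta_V)$ has no associated prime of height $\geq 5$. By (i-b), the same is true of $T^2_X$. Therefore it suffices to show that an obstruction $o(X_A)$ vanishes at a general closed point $x$ of each component of $\mathrm{Sing}(X)$ of codimension 4.

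By (ii-b), the completion of $X$ at $x$ is that of a conical symplectic variety $\mathrm{Spec}\,R$. Its singular locus is smooth of dimension $2n-4$ at the vertex. By (ii-a), the Poisson bracket has rank $2n-4$ there.

If this rank is positive, there are homogeneous $f,g \in R$ of positive degrees with $\{f,g\} = 1$. The derivations $\{f,\cdot\}$ and $\{g,\cdot\}$ commute. They have negative degree, so they are locally nilpotent. Hence $R = R_1\otimes\C[f,g]$ as a graded Poisson algebra, where $R_1$ is their common kernel. Repeating this, we find
$$\hat\O_{X,x} \cong \hat\O_{C,0}[[s]], \qquad s = (s_1,\dots,s_{2n-4}),$$
with $C$ as in Proposition 1.

The formal semi-universal deformation of the isolated singularity $\hat\O_{C,0}$ has the same base as that of $C$. By Proposition 1, this base is a power series ring $B$. Lift the $s_i$ to $\hat\O_{X_A,x}$. Then this ring is flat over $A[[s]]$ with closed fiber $\hat\O_{C,0}$, so it is induced by a local homomorphism $B \to A[[s]]$. The homomorphism lifts to $A'[[s]]$. Hence $\hat\O_{X_A,x}$ lifts to a flat $A'$-algebra, and $o(X_A)$ vanishes at $x$ by (i-a). Q.E.D.
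\vspace{0.2cm}

(vi) {\bf The general case}: Let $X$ be a conical symplectic variety of dimension $2n$, and let $\Y\to\X\to\A^1$ be as in (ii-c).
\vspace{0.2cm}

{\bf Proposition 3}. {\em The module $T^2_{\X/\A^1}$ has no $t$-torsion.}
\vspace{0.12cm}

{\em Proof}. The variety $\X$ has dimension $d = 2n+1$. Its singularities are rational and Gorenstein, since this holds for the fibers of $t$ [El]. Let $V\subset\X$ be the smooth locus of $t$, and let $\omega$ be the relative symplectic form on $V$. The complement of $V$ has codimension $\ge 3$. Its components of codimension 3 are those of the closure $\Sigma$ of $\Sigma^0\subset X$.

Embed $\X$ in $\A^m\times\A^1$ so that $t$ is the last coordinate, and use the notation of (iii) for $W = \X$. Consider the subcomplex
$$K := [\,F_0\M\otimes\Theta_{\A^m\times\A^1/\A^1} \longrightarrow Gr_1^F\M\,]$$
of $\IO^{d-1}_\X$. It fits into a triangle
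\begin{equation}
K \to \IO^{d-1}_\X \stackrel{dt\wedge}\longrightarrow \omega_\X.
\end{equation}
In particular $K^\vee\vert_V = \Omega^1_{V/\A^1}$, and $M := H^1(K)$ is supported on $\X\setminus V$. We shall check that $K$ satisfies the hypothesis of Lemma 3.
\vspace{0.2cm}

{\bf Claim 1}. {\em We have $M/tM = P \oplus P'$, where $P'$ vanishes along $\Sigma^0$, and $P$ is zero or a Cohen-Macaulay module of dimension $2n-2$ supported on $\Sigma$. Moreover $P\vert_{\Sigma^0} = \omega_{\Sigma^0}\otimes\mathcal H$ for a complex local system $\mathcal H$ with finite monodromy.}
\vspace{0.12cm}

{\em Proof}. Since $\Y$ is locally trivial along $Y$, the complex $IC_\Y$ has no vanishing cycles for $t$, and its nearby cycles are $IC_Y$. By the decomposition theorem, $IC_\X$ is a direct summand of $R\Pi_*IC_\Y$. Hence $IC_\X$ has no vanishing cycles, and its nearby cycles form a direct summand of $R\pi_*IC_Y$.

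It follows that the $V$-filtration of $\M$ along $t=0$ is the $t$-adic one, and that the monodromy on nearby cycles is trivial. By the axioms for Hodge modules ([Sa, 3.2.1, 5.1.6]), we have $F_j\M\cap \M t = (F_j\M)t$. Moreover $\N := \M/\M t$, with the induced filtration, underlies a polarizable pure Hodge module on $X$. Thus $Gr^F\N = Gr^F\M/t$, and
$$M/tM = \mathrm{coker}[\,F_0\N\otimes\Theta_{\A^m}\to Gr^F_1\N\,].$$
We decompose $\N$ by strict support; the right hand side decomposes accordingly.

The summand with support $X$ is $IC_X$, and it contributes $H^1(\IO^{2n-1}_X)$. This vanishes along $\Sigma^0$, because at a quotient singularity $\IO^q$ is the sheaf of reflexive $q$-forms. Since $F_0\N = \omega_X$ is torsion free, every other summand $\N_i$ has $F_0\N_i = 0$ and contributes $F_1\N_i$.

Let $P$ be the sum of those $F_1\N_i$ for which the support of $\N_i$ meets $\Sigma^0$. Over $X_{reg}\cup\Sigma^0$ we have
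$$R\pi_*IC_Y = \mathbf{Q}[2n]\oplus R^2\pi_*\mathbf{Q}[2n-2].$$
Here $R^2\pi_*\mathbf{Q}$ is a local system on $\Sigma^0$ whose monodromy permutes the exceptional curves. So each such $\N_i$ is the intersection complex of a variation of Hodge structure with finite monodromy on a component $\Sigma_i^0$ of $\Sigma^0$. This variation becomes a constant Hodge structure $H$ on a finite \'etale cover. In particular its Hodge filtration is flat, which gives the description of $P\vert_{\Sigma^0}$.

Let $q:\Sigma_i'\to\Sigma_i$ be the normalization of the closure of $\Sigma_i^0$ in this cover. By (ii-a), $\Sigma_i'$ is finite over a symplectic variety and \'etale over it in codimension one. So it has canonical, hence rational, singularities. The first non-zero Hodge piece of $IC_{\Sigma_i'}$ is therefore the Cohen-Macaulay sheaf $\omega_{\Sigma'_i}$. Now $\N_i$ is a direct summand of $q_*IC_{\Sigma_i'}\otimes H$, and the two Hodge filtrations start at the same index. As $F_0\N_i=0$, the sheaf $F_1\N_i$ is a direct summand of a sum of copies of $q_*\omega_{\Sigma_i'}$. Q.E.D.
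\vspace{0.2cm}

Let $\bar M$ be the quotient of $M$ by its largest submodule supported in codimension $\geq 4$ in $\X$.
\vspace{0.2cm}

{\bf Claim 2}. {\em $\bar M$ is zero or Cohen-Macaulay of codimension $3$.}
\vspace{0.12cm}

{\em Proof}. Let $x \in \Sigma^0$. The Hamiltonian vector fields on $\X$ kill $t$ and span $T_x\Sigma^0$. Their flows give an isomorphism of analytic germs [Ro]
$$(\X,x) \cong (\Sigma^0,x)\times \mathcal S,$$
where $\mathcal S$ is a threefold germ and $t$ is a function on $\mathcal S$.

The complex $K$ does not depend on the embedding, by (3). Both $IC_\X$ and its nearby cycles are external products near $x$. So $M$ is locally $\omega_{\Sigma^0}\otimes_\C M_{\mathcal S}$ for a finite dimensional $\C[t]$-module $M_{\mathcal S}$, and $\mathcal H$ is identified with the constant sheaf $M_{\mathcal S}/tM_{\mathcal S}$. Hence $\bar M = M$ along $\Sigma^0$. Moreover, on $\Sigma^0$ the kernel of
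$$t^j : M/tM \to t^jM/t^{j+1}M$$
is $\omega_{\Sigma^0}\otimes\mathcal H_j$ for a local subsystem $\mathcal H_j\subset\mathcal H$.

Let $\iota:\Sigma^0\to\Sigma$ be the inclusion. Its complement has codimension $\ge 2$, so $P = \iota_*\iota^*P$. Since the monodromy is finite, $\mathcal H_j$ has a complement in $\mathcal H$. This complement defines a direct summand $P_j$ of $P$.

The module $\bar M$ is supported on $\Sigma$, so it is killed by a power of $t$. Let $M^j\subset\bar M$ consist of the sections which lie in $t^jM$ along $\Sigma^0$. This is a finite filtration, and $G_j := M^j/M^{j+1}$ has no non-zero section supported on $\Sigma\setminus\Sigma^0$. Multiplication by $t^j$ gives a map $P_j\to G_j$, which is an isomorphism on $\Sigma^0$. In the sequence
$$P_j \to G_j \to \iota_*\iota^*G_j \cong \iota_*\iota^*P_j = P_j$$
the composite is the identity and the second map is injective. Hence $G_j\cong P_j$. Thus $\bar M$ is an iterated extension of direct summands of $P$, and the claim follows. Q.E.D.
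\vspace{0.2cm}

The dual of (3) is a triangle $\O_\X\to\IO^1_\X\to K^\vee$. So $H^2(\X,K^\vee) = H^2(\X,\IO^1_\X)$. Put $\eta := dt\wedge\omega^{n-1}$, which is a well-defined $(d-2)$-form on $V$. It gives an exact sequence
$$0\to\Omega^1_{V/\A^1}\stackrel{\eta\wedge}\longrightarrow\Omega^{d-1}_V\stackrel{dt\wedge}\longrightarrow\Omega^d_V\to 0.$$
We have $H^1(V,\Omega^d_V) = 0$, since $\X$ is Gorenstein and $\X\setminus V$ has codimension $\ge 3$. So $\eta\wedge$ is injective on $H^2(V,\Omega^1_{V/\A^1})$. By Lemma 2, the map $H^2(\X,K^\vee)\to H^2(V,\Omega^1_{V/\A^1})$ is therefore zero.

By Claim 2 and Lemma 3, $H^2(V,\Omega^1_{V/\A^1})\cong H^2(V,\Theta_{V/\A^1})$ has no associated prime of height $\geq 5$. By (i-b), neither has $T^2_{\X/\A^1}$. On the other hand, $T^2_{\X/\A^1}$ vanishes along $X_{reg}\cup\Sigma^0$, where $X$ has at worst hypersurface singularities. Its $t$-torsion is thus supported in codimension $\geq 5$ in $\X$, and must be zero. Q.E.D.
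\vspace{0.2cm}

We can now prove Main Theorem. By (i-a) and (ii-b), it suffices to treat an affine variety $X'$ which is \'etale over a conical symplectic variety $X$, and we may shrink $X'$ around any given point. After shrinking, we can lift a standard \'etale presentation of $X'\to X$. This gives an affine scheme $\X'$, \'etale over $\X$, whose fiber over $t=0$ is $X'$.

By Proposition 3, $T^2_{\X'/\A^1}$ has no $t$-torsion. Let $\X_1$ be the fiber of $\X$ over $t=1$. The $\C^*$-action gives an \'etale surjection $\X_1\times\C^*\to\X\setminus X$. The product $\X_1\times\C^*\times\A^1$ is an affine symplectic variety with terminal singularities, and so is every affine variety \'etale over it. Hence $\X'\setminus X'$ is covered by smooth images of such varieties. It is unobstructed by Proposition 2 and (i-a). Lemma 1 now shows that $X'$ is unobstructed. Q.E.D.

\section{Applications}

Here we apply Main Theorem in two situations where a finite dimensional Kuranishi space exists.
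\vspace{0.2cm}

{\bf Corollary 1}. {\em The Kuranishi space of an isolated symplectic singularity is smooth. In particular, any two smoothings of it have diffeomorphic Milnor fibers.}
\vspace{0.12cm}

{\em Proof}. Take an affine neighborhood $X$ which is smooth outside the given point. The completed local ring of the Kuranishi space is a hull for the deformation functor of $X$. By Main Theorem it is a power series ring. In a small ball of the Kuranishi space, the smooth fibers lie over the complement of a closed analytic subset. This complement is connected, and the Milnor fibers form a differentiable fiber bundle over it. Q.E.D.
\vspace{0.2cm}

{\bf Corollary 2}. {\em Let $L$ be an ample line bundle on a normal projective variety $Z$. If $\mathrm{Spec}\bigoplus_{j\ge 0} H^0(Z,L^j)$ has symplectic singularities, then the Kuranishi space of $Z$ is smooth.}
\vspace{0.12cm}

{\em Proof}. Let $R$ be the section ring. Since it has rational singularities, $H^i(Z,L^j) = 0$ for $i>0$ and $j\geq 0$. Let $Z_A$ be a deformation of $Z$. Then $L$ extends to a line bundle $L_A$ on $Z_A$, and $R_A := \bigoplus_j H^0(Z_A,L_A^j)$ is a graded flat deformation of $R$ with $\mathrm{Proj}\,R_A = Z_A$.

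The obstruction to lifting $R_A$ as a graded algebra along a small extension $A'\to A$ is its ordinary obstruction, which lies in the degree zero part of $T^2_R$. It vanishes by Main Theorem. If $R_{A'}$ is a graded lifting, then $\mathrm{Proj}\,R_{A'}$ is a lifting of $Z_A$. Q.E.D.

\end{document}
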